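\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cd}{\cc^2}
\newcommand{\e}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Conservative maps have disconnected Julia sets]{Conservative polynomial diffeomorphisms of $\cd$ have disconnected Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polynomial diffeomorphism of $\cd$ with connected Julia set cannot preserve volume. Previously this was known for hyperbolic maps, by work of Bedford--Smillie and Dujardin. In each degree the Jacobian of such a map stays away from the unit circle, while every nonzero value off the circle occurs in some degree.

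We also show that when the Julia set is disconnected, almost every one of its components is a point.
\end{abstract}
\maketitle

\section*{Introduction}

A hyperbolic polynomial in one variable with connected Julia set has an attracting cycle, because its critical points do not escape. Thus connectedness forces some contraction. We show that in dimension two, as far as volume is concerned, this remains true without hyperbolicity.\\

Let $f$ be a polynomial diffeomorphism of $\cd$ of dynamical degree $d\geq2$. As usual $K^\pm$ is the set of points whose orbit under $f^{\pm1}$ is bounded, and $J^\pm=\partial K^\pm$, $K=K^+\cap K^-$, $J=J^+\cap J^-$. The Jacobian is constant, and $f$ is {\sl conservative} if $\abs{\jac f}=1$. The map is {\sl unstably connected} if for some, or equivalently every, saddle point $p$, the set $K^+\cap W^u(p)$ has no compact component in $W^u(p)\simeq\cc$.

Bedford and Smillie \cite[Theorem 5.1 and Corollary 7.4]{bs6} proved that $J$ is connected iff $f$ or $f^{-1}$ is unstably connected, and that an unstably connected map satisfies $\abs{\jac f}\leq1$. They excluded equality for hyperbolic maps \cite[Corollary A.3]{bs7}. Dujardin gave a dynamical reason for this.

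\begin{thm}[{\cite[Theorem 3.1 and Corollary 3.2]{du}}]\label{thm:du}
A hyperbolic map with connected Julia set has an attracting or a repelling cycle. In particular it is not conservative.
\end{thm}

Without hyperbolicity one cannot ask for an attracting cycle: it may be replaced by a semi-parabolic one, as in the examples of Radu and Tanase \cite{rt}. Whether a conservative map can have a connected Julia set has remained open, see \cite[\S3]{du26}. Our main result settles this, and determines which Jacobians occur.

\begin{thm}\label{thm:main}
If $J$ is connected, then $\abs{\jac f}\neq1$. More precisely:
\begin{enumerate}
\item for every $d\geq 2$ there is $j(d)<1$ such that every unstably connected map of dynamical degree $d$ satisfies $\abs{\jac f}\leq j(d)$;
\item every $a\in\cc^*$ with $\abs a\neq1$ is the Jacobian of a map with connected Julia set.
\end{enumerate}
\end{thm}

The starting point is the theorem of \cite{bs6} that, for an unstably connected map, the B\"ottcher function $\varphi^+$ extends to $J^-\setminus K^+$. In \S\ref{sec:conn} we show by a Hartogs-type argument that $\varphi^+$ then has no monodromy on a large explicit open set, defined by a linear inequality between the Green functions $G^\pm$. Inspecting this set at infinity, we recover the inequality $\abs{\jac f}\leq1$. In the case of equality we obtain an identity between the forward and backward B\"ottcher functions. In \S\ref{sec:cons} we show that no map satisfies this identity. Assertions (1) and (2) are proved in \S\ref{sec:range}.

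In \S\ref{sec:disc} we prove that if $J$ is disconnected, then almost every point for the maximal entropy measure $\mu$ is a component of $K$. This answers \cite[Question 2.12]{du}, and now applies to all conservative maps. We also deduce that $\mu$ always has dimension less than 2, and we obtain Conjecture 3.2 of \cite{du26}, on maps with the same maximal entropy measure.

We do not address the other problem attached to Theorem \ref{thm:du}, namely whether a hyperbolic map without attracting or repelling cycles has a totally disconnected Julia set \cite[Question 3.3]{du}. For this see Dujardin and Lyubich \cite{dl}.

\section{Monodromy for unstably connected maps}\label{sec:conn}

\subsection{Preliminaries on B\"ottcher functions}
By \cite{fm} we may assume that $f=h_{m-1}\circ\cdots\circ h_0$, where $h_n(z,w)=(p_n(z)-a_nw,z)$ and $a_n\neq0$. Here $p_n$ is monic of degree $d_n\geq2$, and centered (it has no term of degree $d_n-1$). Then $d=\prod d_n$ and $\jac f=\prod a_n$. Extend these data $m$-periodically, and define polynomials $z_n$ on $\cd$ by $(z_0,z_{-1})=(z,w)$ and
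$$z_{n+1}+a_nz_{n-1}=p_n(z_n),\qquad n\in\zz.$$
Then $z_n\circ f=z_{n+m}$. In the coordinates $(z_n,z_{n-1})$, $f$ is given by a cyclic permutation of the same factors. So anything proved at the index 0 for unstably connected maps holds at every index.

The following facts are standard \cite{ho,bs1}. For large $R$, the sets
$$V_n^\pm=\set{\abs{z_n}\geq\abs{z_{n\mp1}},\ \abs{z_n}>R}$$
increase to $U^\pm=\cd\setminus K^\pm$ as $n\to\pm\infty$. On $V_n^\pm$ the B\"ottcher functions are defined, using principal roots, by
\begin{equation}\label{eq:product}
\varphi_n^+=z_n\prod_{i\geq n}\Big(\frac{z_{i+1}}{z_i^{d_i}}\Big)^{1/(d_n\cdots d_i)},\qquad
\varphi_n^-=z_n\prod_{i\leq n}\Big(\frac{a_iz_{i-1}}{z_i^{d_i}}\Big)^{1/(d_i\cdots d_n)}.
\end{equation}
They satisfy $\varphi_n^\pm/z_n\to1$ as $z_n\to\infty$, as well as $(\varphi_n^+)^{d_n}=\varphi_{n+1}^+$ and $(\varphi_n^-)^{d_n}=a_n\varphi_{n-1}^-$. Let $(b_n)$ be the unique $m$-periodic solution of
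\begin{equation}\label{eq:b}
b_{n-1}=d_nb_n+\log\abs{a_n},\qquad\text{so that}\qquad \log\abs{\jac f}=-\sum_{n=0}^{m-1}(d_n-1)b_n.
\end{equation}
The Green functions $G^\pm=\lim d^{-N}\log^+\Vert f^{\pm N}\Vert$ are continuous. They vanish exactly on $K^\pm$ and are pluriharmonic on $U^\pm$. We put
$$g^+=d_0G^+,\qquad g^-=G^-.$$
Then $g^+=\log\abs{\varphi_1^+}$ on $V_1^+$ and $g^-=\log\abs{\varphi_{-1}^-}+b_{-1}$ on $V_{-1}^-$. The estimate $\max(G^+,G^-)=\log^+\Vert\cdot\Vert+O(1)$, written at the indices 0 and 1, reads
\begin{equation}\label{eq:growth}
\begin{split}
\log^+\max(\abs{z_0},\abs{z_{-1}})&=\max(g^+/d_0,\,g^-)+O(1),\\
\log^+\max(\abs{z_1},\abs{z_0})&=\max(g^+,\,g^-/d_0)+O(1).
\end{split}
\end{equation}
The {\sl index} of a loop $\gamma\subset U^+$ is $\ind\gamma=\frac1{\pi i}\int_\gamma\partial G^+$. If $\gamma\subset V_n^+$ with $n\geq0$, it is the winding number of $\varphi_n^+$ along $\gamma$, divided by $d_0\cdots d_{n-1}$.

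Suppose that $f$ is unstably connected. Then $\abs{\jac f}\leq1$, so $K^-\setminus K^+$ has zero volume \cite{fm} and equals $J^-\setminus K^+$. Hence \cite[Theorem 2.1 and \S6]{bs6} gives:
\begin{itemize}
\item[(BS)] $\varphi_0^+$ extends to a continuous function $\varphi^+$ on $K^-\setminus K^+$ such that $\varphi^+\circ f=(\varphi^+)^d$.
\end{itemize}

\subsection{A result on the extension of roots}
The next two lemmas are a form of the classical continuity method. The first rests on the index estimate of Andreotti and Frankel \cite{af}.

\begin{lem}\label{lem:local}
Let $\psi$ be $C^2$ and strictly psh near $0\in\cd$, with $\psi(0)=0$. Then $0$ has arbitrarily small open neighborhoods $U$ such that $U\cap\set{\psi>0}$ is nonempty and connected.
\end{lem}

\begin{proof}
This is clear if $d\psi(0)\neq0$, so assume $d\psi(0)=0$. The real Hessian at 0 cannot be nonpositive on a real 3-plane, since such a plane contains a complex line. So it is positive definite on a real 2-plane. Take linear coordinates $(x,y)\in\mathbb R^2\times\mathbb R^2$ in which this plane is $y=0$.

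For $\rho'\ll\rho\ll1$, the function $\psi$ is convex in $x$ on $U=\set{\abs x<\rho,\ \abs y<\rho'}$, and positive on the connected set $U\cap\set{\abs x\geq\rho/2}$. In each disk $y={\rm const}$, the set $\set{\psi\leq0}$ is convex. So every point of the disk where $\psi>0$ is joined to $\set{\abs x\geq\rho/2}$ by a segment in $\set{\psi>0}$.
\end{proof}

Let $\Psi$ be a nowhere vanishing continuous function on a metric space. A continuous $\nu$-th root of $\Psi$ on a closed subset extends to a neighborhood of this subset. Indeed, take any continuous extension $\phi$ and replace it by $\phi\cdot(\Psi/\phi^\nu)^{1/\nu}$.

\begin{lem}\label{lem:hartogs}
Let $\mathcal O\subset\cd$ be open and $\Psi:\mathcal O\to\cc^*$ be holomorphic. Let $\psi$ and $\beta\geq0$ be continuous functions on $\mathcal O$ such that:
\begin{itemize}
\item[-] near $\set{\psi\leq0}$ both are $C^2$, $\psi$ is strictly psh and $\beta$ is psh;
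\item[-] the closure $L$ of $\set{\psi\leq0<\beta}$ in $\mathcal O$ is compact.
\end{itemize}
Then every continuous $\nu$-th root of $\Psi$ on $\set{\psi>0}$ extends to $\set{\psi+\beta>0}$.
\end{lem}

\begin{proof}
For $0\leq t\leq1$ put $\psi_t=\psi+t\beta$ and $Y_t=\set{\psi_t>0}$. Then $Y_t\setminus Y_0\subset L$, so by the maximum principle every component of $Y_t$ meets $Y_0$. Therefore the root has at most one extension to $Y_t$. Since $Y_t=\bigcup_{t'<t}Y_{t'}$ for $t>0$, there is a largest $t$ for which the extension exists.

Lemma \ref{lem:local} applies at every zero $x$ of $\psi_t$. It shows that $x\in\overline{Y_t}$, and that near $x$ our root is the restriction of a single local root of $\Psi$. So the root extends continuously to $\set{\psi_t\geq0}$, hence to an open neighborhood $\mathcal N$ of this set. We have $\psi_t<0$ on the compact set $L\setminus\mathcal N$. If $t<1$, it follows that $Y_{t'}\subset\mathcal N$ for some $t'>t$, a contradiction.
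\end{proof}

\subsection{Continuation of $\varphi^+$}

\begin{thm}\label{thm:index}
If $f$ is unstably connected, then every loop in $\Omega=\set{g^-<g^+}$ has integer index.
\end{thm}

\begin{proof}
Fix a loop $\gamma\subset\Omega$. Choose $s\in(\frac12,1)$ and $\delta>0$ such that
$$\ell:=sg^+-2\delta-g^-$$
is positive on $\gamma$.\\

\noindent{\bf Step 1.} A branch at infinity.\\

Let $Z=\set{g^-\leq sg^+,\ g^+\geq M}$, where $M>\max_\gamma g^+$ is large. By \eqref{eq:growth}, on $Z$ we have
$$\abs{z_0},\abs{z_{-1}}\leq Ce^{sg^+}\quad\text{and}\quad\abs{z_1}\geq C^{-1}e^{g^+}.$$
Hence $Z\subset V_1^+$ and $p_0(z_0)/z_1$ is close to 1. So $z_0$ is large and $\varphi_1^+/z_0^{d_0}$ is close to 1. Thus $z_0(\varphi_1^+/z_0^{d_0})^{1/d_0}$ is a continuous $d_0$-th root of $\varphi_1^+$ on $Z$. It equals $\varphi_0^+$ on $Z\cap V_0^+$, and this set contains $Z\cap K^-$.\\

\noindent{\bf Step 2.} Filling in.\\

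The set $X=\set{\delta\leq g^+\leq M+1,\ g^-\leq sg^+}$ is compact in $U^+$. For large $N$, the function $\Psi=\varphi_0^+\circ f^N$ is therefore defined near $X$. It suffices to show that $\Psi$ has a continuous $d^N$-th root on a set containing $\gamma$.

By (BS) and Step 1 there is such a root on the closed set $X\cap(K^-\cup Z)$. Hence, for some $\eta>0$, there is one on $X\cap(\set{g^-\leq\eta}\cup\set{g^+\geq M})$. Let $\theta(t)=\max(t,0)^3$. On the open set
$$\mathcal O=\set{\delta<g^+<M+1,\ g^-<sg^+}\supset\gamma$$
put
$$\psi=\theta(\eta-g^-)+\theta(g^+-M)-\e(A-\abs z^2-\abs w^2),\qquad\beta=\theta(\ell),$$
where $A>\max_X(\abs z^2+\abs w^2)$ and $\e>0$ is small.

If $\psi>0$ then $g^-<\eta$ or $g^+>M$, so the root is defined on $\set{\psi>0}$. If $\psi\leq0$ then $g^-\geq\eta/2$ and $g^+\leq M+\frac12$. Near such a point $g^\pm$ are pluriharmonic, so $\psi$ is strictly psh and $\beta$ is psh. Moreover $\set{\psi\leq0<\beta}$ is contained in
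$$\set{\eta/2\leq g^-\leq sg^+-2\delta,\ g^+\leq M+\tfrac12},$$
which is compact in $\mathcal O$. By Lemma \ref{lem:hartogs} the root extends to $\set{\psi+\beta>0}$. For small $\e$ this set contains $\gamma$.
\end{proof}

\subsection{Loops near infinity}
We now look for loops of fractional index.

\begin{lem}\label{lem:loop}
Let $p$ be a monic polynomial of degree $k\geq2$ whose critical values lie in $D(0,c)$, and let $r$ be such that $\abs p>3c$ outside $D(0,r)$. Let $E(x,T)$ be holomorphic near $\set{\abs x\leq r,\ \abs T\geq T_0}$, with
$$E(x,T)=-p(x)/T+O(T^{-2}).$$
Assume that along every loop in $\set{\re E<0}$ the winding number of $T$ is a multiple of $k$. Then for all large $T$, $E(\cdot,T)$ has exactly one zero in $D(0,r)$, not counting multiplicity. In particular $p$ has only one zero.
\end{lem}

\begin{proof}
As $T\to\infty$, $q_T=-TE(\cdot,T)$ tends to $p$. So for large $T$, $q_T$ is a proper map of degree $k$ from $q_T^{-1}(D(0,2c))$ onto $D(0,2c)$. It has $k-1$ critical points counted with multiplicity, and its critical values lie in $D(0,c)$.

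Fix a large $\rho$ and write $T=\rho e^{it}$. The $k$ solutions of $q_T(x)=ce^{it}$ are simple, and close to those of $p(x)=ce^{it}$. Hence they are permuted cyclically when $t$ increases by $2\pi$. Along the paths they describe, $E=-c/\rho<0$.

Suppose that for one such $T$ a critical value $v$ of $q_T$ satisfies $\re(v/T)>0$. Then the preimage under $q_T$ of the half-disk $\set{\abs\zeta<2c,\ \re(\zeta/T)>0}$ has a component of degree at least 2. In this component $\re E<0$, and two of the above solutions are joined by a path with $T$ constant. The first is also carried to the second by $j$ turns of $T$, for some $0<j<k$. The resulting loop contradicts our assumption.

So $\re(v/T)\leq0$ for all large $T$ and all critical values $v$. The symmetric functions of the $k-1$ numbers $v/T$ are holomorphic in $1/T$ and vanish at $T=\infty$. These numbers are therefore given by convergent Puiseux series in $1/T$ without constant term. Such a series takes values of positive real part unless it is zero. Hence all $k-1$ critical points of $q_T$ are among its $k$ zeros, which means that the zeros coincide. The last assertion follows by letting $T\to\infty$.
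\end{proof}

\begin{prop}\label{prop:b}
If $f$ is unstably connected, then $b_n\geq0$ for every $n$. If $b_n=0$, then $p_n(z)=z^{d_n}$, and for every large $T$ there is exactly one point of $V_{n+1}^+\cap V_{n-1}^-$ with
\begin{equation}\label{eq:single}
\abs{z_n}<1\quad\text{and}\quad\varphi_{n+1}^+=-a_n\varphi_{n-1}^-=T.
\end{equation}
\end{prop}

\begin{proof}
We may take $n=0$. Let $x=z_0$ stay in a bounded disk and let $z_1$ be large. The point then lies in $V_1^+\cap V_{-1}^-$. Since the $p_i$ are centered, \eqref{eq:product} gives $\varphi_{\pm1}^\pm=z_{\pm1}+O(1/z_{\pm1})$. So $x$ and $T=\varphi_1^+$ are coordinates on this region. From $-a_0z_{-1}=z_1-p_0(x)$ we get
$$E:=\log\frac{-a_0\varphi_{-1}^-}{\varphi_1^+}=-\frac{p_0(x)}T+O(T^{-2}),$$
and by \eqref{eq:b}
\begin{equation}\label{eq:difference}
g^--g^+=d_0b_0+\re E.
\end{equation}
The index of a loop in this region is the winding number of $T$ divided by $d_0$.

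If $b_0<0$, a large circle $\set{x=0,\ \abs T=\rho}$ lies in $\Omega$ and has index $1/d_0$. This contradicts Theorem \ref{thm:index}. If $b_0=0$, the same theorem shows that the assumption of Lemma \ref{lem:loop} holds. Since $p_0$ is centered, it follows that $p_0(z)=z^{d_0}$. We may then take $r=1$ in the lemma, which gives \eqref{eq:single}.
\end{proof}

\begin{rmk}
The critical points of $E(\cdot,T)$ are tangencies between the foliations defined by $\partial G^+$ and $\partial G^-$. This tangency locus was studied by Lyubich and Robertson \cite{lr}, among others. Note also that for $m>1$ the inequalities $b_n\geq0$ are stronger than $\abs{\jac f}\leq1$.
\end{rmk}

\section{Conservative maps}\label{sec:cons}

\begin{thm}\label{thm:strict}
If $f$ is unstably connected, then $\abs{\jac f}<1$.
\end{thm}

\begin{proof}
Suppose not. By Proposition \ref{prop:b} and \eqref{eq:b}, all the $b_n$ vanish. So for every $n$ we have $\abs{a_n}=1$ and $p_n(z)=z^{d_n}$, and \eqref{eq:single} has exactly one solution for large $T$. We shall contradict this by expanding at infinity.

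Choose $\lambda_n$ of modulus 1 with $\lambda_{n+1}=a_n\lambda_{n-1}$. Put $u_n=z_n/\lambda_n$ and $\Phi_n^\pm=\varphi_n^\pm/\lambda_n$. Then
$$u_{n+1}+u_{n-1}=c_nu_n^{d_n},\qquad\Phi_{n\pm1}^\pm=c_n(\Phi_n^\pm)^{d_n},$$
where $c_n=\lambda_n^{d_n}/\lambda_{n+1}$ has modulus 1. The two directions of time now play symmetric roles. Taking $\lambda_0^{d_0d_1-1}=a_1$ and $\lambda_1=\lambda_0^{d_0}$, we arrange that $c_0=c_1=1$. This normalization is used only in Step 4.\\

\noindent{\bf Step 1.} Expansions.\\

On $V_1^+$ we have $\Phi_1^+=u_1+O(1)$. So for large $T$ and $\abs x\leq\abs T/2$, there is a unique point of $V_1^+$ with $u_0=x$ and $\Phi_1^+=T$. Let $Y^+(T,x)=T+O(1)$ be the value of $u_1$ there. At this point put
$$T_1=T,\qquad T_{n+1}=c_nT_n^{d_n},\qquad\e_n=u_n-T_n.$$
By \eqref{eq:product}, $\e_n=O(u_{n-1}/u_n)=O(1/T_{n-1})$ for $n\geq2$. The recurrence relation gives
\begin{equation}\label{eq:rec}
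u_n=T_n\Big(1+\frac{u_{n-1}+\e_{n+1}}{T_{n+1}}\Big)^{1/d_n}.
\end{equation}
Therefore, uniformly in $x$,
$$\e_2=(1+o(1))\frac{T}{d_2c_2T_2^{d_2-1}},\qquad\e_1=(1+o(1))\frac{x+\e_2}{d_1c_1T^{d_1-1}}.$$
Write $Y^+(T,x)=T+\sum_jA_j^+(T)x^j$. Evaluating at $x=0$, and using the Cauchy formula on $\abs x=1$ and on $\abs x=\abs T/2$, we get
\begin{equation}\label{eq:A}
A_0^+\sim\frac{T^{2-d_1d_2}}{d_1d_2c_2c_1^{d_2}},\qquad A_1^+\sim\frac{T^{1-d_1}}{d_1c_1},\qquad A_j^+=O(T^{-d_1})\quad(j\geq2).
\end{equation}
Define $Y^-$ and $A_j^-$ in the same way, with every index $n$ replaced by $-n$.

Let $k=d_0$ and $B_j=A_j^+(T)+A_j^-(-T)$, and put
$$H_T(x)=c_0x^k-Y^+(T,x)-Y^-(-T,x)=c_0x^k-\sum_jB_jx^j.$$
The zeros of $H_T$ correspond to the points where $\Phi_1^+=-\Phi_{-1}^-=T$. By \eqref{eq:single} there is only one of them, say $\xi$, in the unit disk. Now $H_T\to c_0x^k$ uniformly on the closed disk. So $\xi\to0$ and $H_T=(x-\xi)^kh_T$, where $h_T\to c_0$ uniformly. Comparing coefficients, we find
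$$B_0=-(c_0+o(1))(-\xi)^k,\qquad B_1=O(\xi^{k-1}),\qquad B_{k-1}=(kc_0+o(1))\xi.$$
With $e=\min(d_1,d_{-1})$, it follows from this and \eqref{eq:A} that
\begin{align}
&B_1=O(T^{-2e})\ \text{ and }\ B_0=O(T^{-ek})&&\text{if }k\geq3,\label{eq:k3}\\
&B_1^2=-(4c_0+o(1))B_0&&\text{if }k=2.\label{eq:k2}
\end{align}

\noindent{\bf Step 2.} The leading terms.\\

We first show that $d_1=d_{-1}$. Otherwise, by symmetry, we may assume that $e=d_1<d_{-1}$. Then $\abs{B_1}\sim\abs T^{1-e}/e$, which is incompatible with \eqref{eq:k3}. In case \eqref{eq:k2} it gives $\abs{B_0T^{2e-2}}\to1/(4e^2)$. But by \eqref{eq:A} this limit is $1/(2e)$ if $d_2=2$, and 0 otherwise. So $d_1=d_{-1}$.

The same holds at every index, so $d_{\pm1}=e$ and $d_{\pm2}=k$. Put
$$\omega_n=(-1)^{d_{n+1}}c_{n-1}/c_{n+1},\qquad\abs{\omega_n}=1.$$
Then \eqref{eq:A} yields
$$B_1=\frac{(-1)^eT^{1-e}}{ec_{-1}}\big(\omega_0-1+o(1)\big),\qquad
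B_0=\frac{(-1)^{k(e+1)}T^{2-ek}}{ekc_0c_{-1}^k}\big(\omega_0^k\omega_1+\overline{\omega_{-1}}+o(1)\big).$$
If $k\geq3$, \eqref{eq:k3} gives $\omega_0=1$ and $\omega_1+\overline{\omega_{-1}}=0$. If $k=2$, \eqref{eq:k2} gives
$$(\omega_0-1)^2=-2e(\omega_0^2\omega_1+\overline{\omega_{-1}}).$$
Divide the last relation by $-2\omega_0$ and shift the indices. We conclude that for every $n$,
\begin{equation}\label{eq:omega}
1-\re\omega_n=d_{n+1}\big(\omega_n\omega_{n+1}+\overline{\omega_n\omega_{n-1}}\big),\qquad\text{and $\omega_n=1$ if $d_n\geq3$.}
\end{equation}

\noindent{\bf Step 3.} Reduction to quadratic maps.\\

If $\omega_n=1$, then \eqref{eq:omega} says that $\omega_{n+1}=-\overline{\omega_{n-1}}$. Two numbers of modulus 1 whose sum is real and positive are conjugate. So if $\omega_n\neq1$, then
\begin{equation}\label{eq:omega2}
\omega_{n+1}=\omega_{n-1}\quad\text{and}\quad1-\re\omega_n=2d_{n+1}\re(\omega_n\omega_{n+1}).
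\end{equation}

Suppose that $\omega_0=1$. For $n=\pm1$, either $\omega_n=1$, or \eqref{eq:omega2} gives $1-\re\omega_n=2d_0\re\omega_n$. In both cases $\re\omega_n>0$, and this contradicts $\omega_1=-\overline{\omega_{-1}}$. Hence no $\omega_n$ equals 1.

Consequently all the $d_n$ equal 2, the sequence $(\omega_n)$ is 2-periodic, and
$$1-\re\omega_0=4\re(\omega_0\omega_1)=1-\re\omega_1.$$
So $\omega_1$ is $\omega_0$ or $\overline{\omega_0}$, and the latter would give $\re\omega_0=-3$. Thus $\omega_n=\omega$ is constant, and $\sigma=\omega+\omega^{-1}$ satisfies
\begin{equation}\label{eq:sigma}
4\sigma^2+\sigma-10=0.
\end{equation}
In particular $\sigma$ is irrational.\\

\noindent{\bf Step 4.} The next term.\\

Let $x=X/T$ with $X$ bounded, so that $\e_1=O(T^{-2})$. From \eqref{eq:rec} we get
\begin{align*}
\e_3&=\frac1{2c_1c_2c_3T^2}+O(T^{-5}),\\
\e_2&=\frac{T+\e_1+\e_3}{2c_1c_2T^2}-\frac1{8c_1^3c_2^2T^4}+O(T^{-7}),\\
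\e_1&=\frac{x+\e_2}{2c_1T}-\frac{(x+\e_2)^2}{8c_1^2T^3}+O(T^{-8}).
\end{align*}
After substitution this becomes
$$Y^+\Big(T,\frac XT\Big)=T+\Big(\frac X{2c_1}+\frac1{4c_1^2c_2}\Big)\frac1{T^2}
+\Big(\frac1{c_1^3c_2^2c_3}-\frac1{4c_1^4c_2^2}-\frac{X^2}{c_1^2}\Big)\frac1{8T^5}+O(T^{-8}).$$
The same formula gives $Y^-(-T,X/T)$ once $T,X,c_n$ are replaced by $-T,-X,c_{-n}$. Since $c_0=c_1=1$, we have
$$(c_1,c_2,c_3)=(1,\omega^{-1},\omega^{-1}),\qquad(c_{-1},c_{-2},c_{-3})=(\omega,\omega,\omega^2).$$
Therefore $T^2H_T(X/T)=P(X)-Q(X)/(8T^3)+O(T^{-6})$, where
\begin{align*}
P(X)&=X^2-\tfrac12(1-\omega^{-1})X-\tfrac14(\omega+\omega^{-3}),\\
Q(X)&=\omega^3-\omega^{-7}-\tfrac14(\omega^2-\omega^{-6})-(1-\omega^{-2})X^2.
\end{align*}
This function of $X$ has a double zero at $T\xi$, and $T\xi=O(TB_1)$ is bounded. Hence $P=(X-X_0)^2$, with $X_0^2=-\frac14(\omega+\omega^{-3})$. The vanishing of the derivative at $T\xi$ gives $T\xi=X_0+O(T^{-3})$. The vanishing of the function then gives $Q(X_0)=0$.

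Now
$$4\omega^2Q(X_0)=4(\omega^5-\omega^{-5})-(\omega^4-\omega^{-4})+(\omega-\omega^{-1})(\omega^2+\omega^{-2}).$$
Dividing by $\omega-\omega^{-1}$, which is nonzero because $\sigma\neq\pm2$, we obtain
$$0=4\sigma^4-\sigma^3-11\sigma^2+2\sigma+2=(4\sigma^2+\sigma-10)\Big(\sigma^2-\frac\sigma2-\frac18\Big)+\frac{6-23\sigma}8.$$
By \eqref{eq:sigma}, $\sigma=6/23$. This contradicts the irrationality of $\sigma$.
\end{proof}

If $J$ is connected, Theorem \ref{thm:strict} applies to $f$ or to $f^{-1}$, so $\abs{\jac f}\neq1$. By \cite[Proposition 1.7]{du}, the inequality $\abs{\jac f}\leq 1$ for transversely connected maps \cite[Corollary 1.8]{du} also becomes strict.

\section{The range of the Jacobian}\label{sec:range}

\subsection{A gap in each degree}
We prove assertion (1) of Theorem \ref{thm:main}. Large coefficients are handled by Theorem \ref{thm:index}. For related results on the disconnectedness of degenerating maps, see Cantat and Dujardin \cite[\S6]{cd}.

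\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Suppose there is a sequence of unstably connected maps of degree $d$, in normal form, with $\abs{\jac f}\to1$. We omit the index of the sequence and extract subsequences freely. We may assume that $m$ and the $d_n$ are fixed. By Proposition \ref{prop:b} and \eqref{eq:b}, $b_n\to0$ and $\abs{a_n}\to1$. Write
$$p_n(z)=z^{d_n}+\sum_{i\geq2}p_{n,i}z^{d_n-i},\qquad\rho=\max_{n,i}\abs{p_{n,i}}^{1/i}.$$

If $\rho$ stays bounded, the maps converge to a conservative map. By Theorem \ref{thm:strict}, this limit is not unstably connected. But a compact component in an unstable manifold persists under perturbation \cite[proof of Corollary 2.2]{du}, so we have a contradiction.

So $\rho\to\infty$. After a shift of indices, the maximum is attained for $n=0$. With $k=d_0$, the polynomials $\rho^{-k}p_0(\rho X)$ converge to a monic centered polynomial $P\neq X^k$, which has at least two zeros. Apply Lemma \ref{lem:loop} to $\log(1-P(X)/\tau)$. We obtain a loop $\Gamma$ in the $(X,\tau)$-space on which $0<\abs{1-P(X)/\tau}<1$, and along which the winding number of $\tau$ is not a multiple of $k$.

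Let $\gamma$ be the image of $\Gamma$ under $(z_0,z_1)=(\rho X,\rho^k\tau)$. On $\gamma$ we have
$$\abs{z_0}=O(\rho),\qquad\abs{z_{\pm1}}\asymp\rho^k\geq\rho^2,\qquad-a_0z_{-1}/z_1\to1-P(X)/\tau.$$
For our maps one can take $R=C\rho$ with $C$ fixed. The $i$-th ratio in \eqref{eq:product} is then $1+O(\rho^2/z_i^2)+O(1/z_i)$. Hence $\gamma\subset V_1^+\cap V_{-1}^-$, and $\varphi_{\pm1}^\pm/z_{\pm1}\to1$ uniformly on $\gamma$. As in \eqref{eq:difference},
$$g^--g^+\to\log\abs{1-P(X)/\tau}<0.$$
So eventually $\gamma\subset\Omega$ and $\ind\gamma\notin\zz$. This contradicts Theorem \ref{thm:index}.
\end{proof}

\subsection{Examples}
For small $a$ the maps below are the familiar solenoidal ones. The bound in the next proposition tends to 1 as $d\to\infty$. Together with passage to the inverse map, this proves Theorem \ref{thm:main}(2).

\begin{prop}\label{prop:example}
If $d\geq3$ and $0<\abs a\leq(1-2/d)\,d^{-1/(d-1)}$, then $f(z,w)=(z^d-aw,z)$ has a connected Julia set.
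\end{prop}

\begin{proof}
Put $R=2^{1/(d-1)}$ and $r=(2/d)^{1/(d-1)}$, so that $r^d+\abs aR\leq r$. We work on the line $w=0$, where $z_{-1}=0$ and each $z_n$, $n\geq0$, is a polynomial in $z$. As soon as $\abs{z_n}$ exceeds $R$, the sequence $\abs{z_n}$ increases to infinity. So $K^+\cap\set{w=0}$ is the decreasing intersection of the compact sets $L_n=\set{\abs{z_n}\leq R}$.

If $\abs{z_i}\leq r$ for some $i\geq0$, then $\abs{z_{i-1}}\leq R$, and by induction $\abs{z_j}\leq r$ for all $j\geq i$. Hence outside $L_n$ we have $\abs{dz_i^{d-1}}\geq2$ for $0\leq i<n$. It follows that
$$\abs{z_{i+1}'}\geq2\abs{z_i'}-\abs{z_{i-1}'}.$$
Since $z_{-1}'=0$ and $z_0'=1$, we get $\abs{z_n'}\geq1$. So $z_n$ has no critical point outside $L_n$, and $L_n$ is connected.

Thus a large disk in the line $w=0$ has its boundary outside $K^+$, and meets $K^+$ in a nonempty connected set. By \cite[Theorem 1.5]{du}, this implies that $J$ is connected.
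\end{proof}

Our proof of the gap is not effective. Proposition \ref{prop:example} shows that the best constant satisfies $1-j(d)=O(\log d/d)$.

\begin{question}
What is the order of magnitude of $1-j(d)$ for the best constant $j(d)$?
\end{question}

\section{Consequences of disconnectedness}\label{sec:disc}

Let $\mu$ be the measure of maximal entropy, and $\chi^-<0<\chi^+$ its exponents. Dujardin proved that if $f$ is not unstably connected, then for $\mu$-a.e.\ $x$ the component of $x$ in $K^+\cap W^u(x)$ is $\set x$ \cite[Theorem 2.10 and its proof]{du}. For hyperbolic maps with $J$ disconnected, he deduced that almost every component of $J$ is a point. Pesin charts can replace the local product structure used there.

\begin{thm}\label{thm:points}
If $J$ is disconnected, then for $\mu$-a.e.\ $x$ the component of $x$ in $K$ is $\set x$.
\end{thm}

\begin{proof}
Neither $f$ nor $f^{-1}$ is unstably connected, so the leafwise result holds in both directions. Pesin theory (see \cite{bls}) attaches to $\mu$-a.e.\ $x$ a closed affine bidisk $\mathbb B_x$ centered at $x$, with the following properties.
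\begin{itemize}
\item[-] $f$ sends the vertical boundary of $\mathbb B_x$ outside $\mathbb B_{f(x)}$, and $f(\mathbb B_x)$ meets $\partial\mathbb B_{f(x)}$ only in its vertical part.
\item[-] The points of $\mathbb B_x$ whose forward (resp.\ backward) orbit stays in the corresponding bidisks form a closed disk $W^s_{\rm loc}(x)$ (resp.\ $W^u_{\rm loc}(x)$).
\item[-] The points that do so for $n$ backward iterates lie within $C\kappa^n$ of $W^u_{\rm loc}(x)$, for uniform constants $C$ and $\kappa<1$.
\end{itemize}
By Lusin's theorem there is a compact set $\Lambda$ of positive measure on which $\mathbb B_y$ and $W^u_{\rm loc}(y)$ vary continuously, and such that $\set y$ is a component of $K\cap W^u_{\rm loc}(y)$ for every $y\in\Lambda$. Almost every $x$ visits $\Lambda$ infinitely often and is a component of $K\cap W^s_{\rm loc}(x)$.

Suppose that the component of such an $x$ in $K$ is not a point. Then it contains a nontrivial continuum $C_0$ with $x\in C_0\subset\mathbb B_x$. Define $C_n$ inductively as the component of $f^n(x)$ in $f(C_{n-1})\cap\mathbb B_{f^n(x)}$. Since $C_0\not\subset W^s_{\rm loc}(x)$, we have $C_n\neq f(C_{n-1})$ for some $n$. This $C_n$ reaches the vertical boundary of its bidisk. By the first property, so do all the following ones.

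Take a sequence of visits to $\Lambda$ along which $f^n(x)\to y\in\Lambda$ and $C_n$ converges in the Hausdorff topology. The limit is a nontrivial continuum in $K$ containing $y$. By the third property it lies in $W^u_{\rm loc}(y)$. This contradicts the choice of $\Lambda$.
\end{proof}

Recall that $\chi^+\geq\log d$ \cite{bs3}, with equality iff $f$ is unstably connected (\cite{bs5} and \cite[Theorem 7.3]{bs6}). By Young's formula \cite{y}, the Hausdorff dimension of $\mu$ is
$$\dim\mu=\Big(\frac1{\chi^+}+\frac1{\abs{\chi^-}}\Big)\log d.$$
By Theorem \ref{thm:strict}, $f$ and $f^{-1}$ are never both unstably connected. We obtain the following.

\begin{cor}
Every polynomial diffeomorphism of $\cd$ with $d\geq2$ satisfies $\dim\mu<2$. If $f$ is conservative, then $\chi^+=-\chi^->\log d$, and $\mu$-almost every point is a component of $K$.
\end{cor}

Finally, Dujardin proved that two polynomial diffeomorphisms of positive entropy with the same maximal entropy measure share an iterate, provided that one of them is not conservative, or that both are conservative and one has a disconnected Julia set \cite[Theorems 2.1 and 3.1]{du26}. He conjectured that the disconnectedness assumption is unnecessary. By Theorem \ref{thm:main} it always holds.

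\begin{cor}
If two polynomial diffeomorphisms $f$ and $g$ of $\cd$ of positive entropy have the same measure of maximal entropy, then $f^N=g^M$ for some nonzero integers $N$ and $M$.
\end{cor}

\end{document}
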